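\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\vol}{\mathop{\mathrm{vol}}\nolimits}
\newcommand{\ord}{\mathop{\mathrm{ord}}\nolimits}
\newcommand{\ent}{\mathop{\mathrm{ent}}\nolimits}
\newcommand{\supp}{\mathop{\mathrm{supp}}\nolimits}

\begin{document}
\title[Extremal polynomials and valuative criteria]
{Extremal polynomials of nodal curves and\\ valuative criteria for K-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

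\begin{abstract}
The K-stability of a Fano manifold can be tested on one divisorial valuation at
a time. We show that this fails for general polarizations, and that no fixed
number of valuations repairs it.

For all $n\geq2$ and $N\geq1$ we construct a K-unstable polarized $n$-fold which
is uniformly stable with respect to all convex combinations of $N$ divisorial
valuations, and hence with respect to all normal test configurations whose
central fibre has at most $N$ components. In particular, uniform valuative
stability implies neither K-semistability nor the existence of a constant scalar
curvature K\"ahler metric. There are examples with ample canonical bundle, and
examples in every birational class of surfaces.

The instability is read off from a polynomial attached to
a nodal curve with many components.
\end{abstract}
\maketitle

In this paper we ask how many valuations it takes to detect that a polarized
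manifold is unstable, and we
show that the number is unbounded. Recall that a polarized manifold $(M,L)$ is
\emph{K-semistable} if all its test configurations have nonnegative
Donaldson--Futaki invariant~\cite{Do1,tian}, and \emph{K-unstable} otherwise. In
the latter case $c_1(L)$ contains no K\"ahler metric of constant scalar
curvature (CSC)~\cite{Do2}.

The converse direction has recently been clarified. J.~Liu~\cite{JLiu} has given
a K-polystable fivefold with no CSC metric. On the other hand, after the work of
Boucksom--Jonsson~\cite{BJ3} and Darvas--Zhang~\cite{DZ},
Trusiani~\cite{trusiani} has shown that the existence of such a metric is
equivalent to uniform K-stability modulo automorphisms. This leaves the problem
of testing the condition. For $L=-K_M$, Li and Xu~\cite{LX} showed that it is
enough to consider the special degenerations of Tian~\cite{tian}, whose central
fibre is irreducible. Fujita and Li~\cite{fujita,li} turned this into the
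\emph{valuative criterion}, on which most explicit work on Fano varieties now
depends.

Dervan and Legendre~\cite{DL} extended the invariant in this criterion to all
polarizations. If $M$ has dimension $n$ and $\Gamma$ is a prime divisor over $M$
with log discrepancy $A(\Gamma)$, they consider (up to normalization)
\begin{equation*}
\beta(\Gamma)=A(\Gamma)+\frac{d}{dt}\Big|_{t=0}S_{L+tK_M}(\Gamma),\qquad
S_L(\Gamma)=\frac1{L^n}\int_0^\infty\vol(L-\lambda\Gamma)\,d\lambda.
\end{equation*}
One calls $(M,L)$ \emph{uniformly valuatively stable} if $\beta/S_L$ has a
positive lower bound. This is an open condition on $L$, by a theorem of
Y.~Liu~\cite{YLiu}. Boucksom and Jonsson~\cite{BJ2} extended $\beta$ and $S_L$
to functionals $\beta(\mu)$ and $\|\mu\|$ of \emph{divisorial measures} $\mu$,
that is, of finite convex combinations of divisorial valuations. A test
configuration gives such a measure, with one atom for each component of its
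central fibre, and a positive lower bound for $\beta(\mu)/\|\mu\|$ over all
$\mu$ implies uniform K-stability.

One would like to know whether single valuations suffice, as they do for Fano
manifolds. To our knowledge this has remained open. Test configurations with
integral central fibre are shown in~\cite{noncollapsed} to suffice for a class
of polarized surfaces, and Question~13.5 of that paper asks how far such a
reduction extends. The example of~\cite{JLiu} does not decide the matter, since
it is K-semistable and has a $\C^\times$ action. We obtain a negative answer in
a strong form.

\begin{thm}\label{main}
For any $n\geq2$ and $N\geq1$ there is a smooth complex projective $n$-fold $M$
without nonzero holomorphic vector fields, and an ample $\Q$-line bundle $L$ on
$M$, such that\textup:
\begin{itemize}
\item $(M,L)$ is K-unstable, so $c_1(L)$ contains no CSC or extremal K\"ahler
metric\textup;
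\item $\beta(\mu)\geq\frac12\|\mu\|$ for every divisorial measure $\mu$ with at
most $N$ atoms.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
In every dimension $n\geq2$, uniform valuative stability does not imply
K-semistability. Neither does uniform K-stability with respect to the normal
test configurations whose central fibre has at most $N$ irreducible components,
for any given $N$.
\end{cor}

Our construction has a parallel in work of Apostolov, Calderbank, Gauduchon and
T\o nnesen-Friedman~\cite{ACGT}, who build on~\cite{szekelyhidi,TF}. They
describe the stability of certain projective bundles by one function of the
momentum coordinate, the \emph{extremal polynomial}. Its values are the
(modified) Futaki invariants of the deformations to the normal cone of a
section, and negative curvature of the base can make it dip below zero in the
\emph{interior} of the momentum interval. The degeneration which sees such a dip
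has two components: the original manifold, and a projective bundle over the
section. If the base is a nodal curve with $m$ components, there are $m+1$
components instead. Moreover we can arrange that nearly all of the negative
curvature of the base is carried by its nodes, so that the dip is a collective
effect of many components.

That curves of high genus and small degree destabilize a surface is due to
Ross--Thomas~\cite{RT}, Ross~\cite{ross} and Panov--Ross~\cite{PR}. What has to
be proved here is that a small number of valuations, however they are chosen,
cannot reproduce the effect.

We begin in section~\ref{valuations} by recalling the results that we use, and
by writing $\beta(\mu)$ as an integral along a path of effective divisors. In
section~\ref{unstable} we introduce the extremal polynomial of a nodal curve,
construct our surfaces and show that they are unstable. Section~\ref{stable}
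contains the lower bound for $\beta$. It rests on a counting inequality on the
surface (\S\ref{counting}), which we carry over to higher dimensions by taking
products with small curves (\S\ref{products}). The outcome is the following more
precise result, in which only the centres of the valuations are counted.

\begin{thm}\label{precise}
Let $X_0$ be a smooth projective surface, let $n\geq2$, and let $Y$ be a product
of $n-2$ curves of genus two. For all large $m$ there is a blow-up $X_1$ of
$X_0$ in finitely many points, and a double cover $X_2$ of $X_1$ with ample
canonical bundle, with the following property. For $X=X_1$ and for $X=X_2$, the
manifold $M=X\times Y$ has no nonzero holomorphic vector fields, and it has an
ample $\Q$-line bundle $L$ such that\textup:
\begin{itemize}
\item $(M,L)$ is destabilized by a normal test configuration whose central fibre
is reduced and has $m+1$ components\textup;
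\item $\beta(\mu)\geq\frac12\|\mu\|$ for every divisorial measure $\mu$ whose
atoms have at most $m/(480n)$ distinct centres on $M$.
\end{itemize}
\end{thm}

We close in section~\ref{examples} with an explicit rational surface and two
questions. An intersection-theoretic estimate, which is needed only for
$n\geq3$, is proved in the appendix.

\tableofcontents

\section{Divisorial measures and the $\beta$-invariant}\label{valuations}

In this section $M$ is any smooth complex projective $n$-fold, $L$ is an ample
$\Q$-line bundle and $V=L^n$. Throughout the paper, a \emph{model} is a smooth
projective variety with a birational morphism to the variety in question. We
write line bundles additively and suppress pullbacks.

\subsection{Test configurations and divisorial measures}\label{measures}

Let $(\cX,\cL)$ be a normal ample test configuration. For $k$ large and
divisible it induces a filtration of $H^0(M,kL)$, with total weight $W_k$ say.
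We normalize the Donaldson--Futaki invariant as in~\cite{BHJ}, so that
\begin{equation}\label{DF}
\frac{W_k}{k\,h^0(M,kL)}=\text{const}-\frac{\DF(\cX,\cL)}{2k}+O(k^{-2}).
\end{equation}
(The sign is opposite to that of~\cite{ACGT}.)

A \emph{divisorial valuation} is either the trivial valuation, for which we put
$A=0$, or of the form $v=a\ord_\Gamma$, where $a\in\Q_{>0}$ and $\Gamma$ is a
prime divisor on a model of $M$. In the second case $A(v)=aA(\Gamma)$, and the
\emph{centre} of $v$ is the image of $\Gamma$ in $M$. A \emph{divisorial
measure} is a probability measure $\mu=\sum_i\mu_i\delta_{v_i}$, with finitely
many distinct divisorial valuations $v_i$ and with $\mu_i>0$.

Given real numbers $c=(c_i)$, we filter $H^0(M,kL)$ by assigning to a section
$\sigma$ the weight $\min_i(v_i(\sigma)+kc_i)$. Let $S_L(c)$ be the limit of the
mean weight divided by $k$. We use the following results of
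Boucksom--Jonsson~\cite{BJ1,BJ2}, and refer to~\cite{BHJ} for the functionals of
a test configuration.
\begin{itemize}
\item The \emph{energy} of $\mu$ is
$\|\mu\|=\|\mu\|_L=\max_c\bigl(S_L(c)-\sum_i\mu_ic_i\bigr)$. It extends to a
differentiable function of $L$ on the ample cone, homogeneous of degree one.
Writing $\nabla_\gamma$ for the derivative in the direction of a class $\gamma$,
one defines
\begin{equation}\label{beta}
\beta(\mu)=\textstyle\sum_i\mu_iA(v_i)+\nabla_{K_M}\|\mu\|.
\end{equation}
\item If $(\cX,\cL)$ has central fibre $\sum_ib_i\cE_i$, then the restrictions
$v_i$ of $b_i^{-1}\ord_{\cE_i}$ to $\C(M)$ are divisorial valuations. The
measure $\mu$ with masses $\mu_i=b_i\,\cE_i\cdot\cL^n/V$ satisfies
$\DF(\cX,\cL)\geq\beta(\mu)$. Furthermore $\|\mu\|$ is the minimum norm
$I^{\rm NA}-J^{\rm NA}$ of $(\cX,\cL)$, with respect to which uniform
K-stability is defined.
\end{itemize}
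For the Dirac mass at $\ord_\Gamma$ we recover $S_L(\Gamma)$ and
$\beta(\Gamma)$. Thus Corollary~\ref{cor} follows from Theorem~\ref{main}.

\subsection{Volumes}\label{volumes}

Let $\alpha$ be a big class on a model of $M$. We need some standard properties
of the volume~\cite{laz}, and of the positive intersection product
$\langle\alpha^{n-1}\rangle$ of Boucksom--Favre--Jonsson~\cite{BFJ}. The latter
is a curve class which depends continuously on $\alpha$. If $n=2$ it is the
positive part in the Zariski decomposition of $\alpha$.
\begin{enumerate}
\renewcommand{\labelenumi}{(V\arabic{enumi})}
\item The volume is locally Lipschitz on the space of all classes. On the big
cone $\vol^{1/n}$ is concave and increasing, and the derivative of $\vol$ at
$\alpha$ is $n\langle\alpha^{n-1}\rangle$. Also
$\langle\alpha^{n-1}\rangle\cdot L\geq\vol(\alpha)^{(n-1)/n}V^{1/n}$.
\item If $\alpha$ is the class of a $\Q$-divisor and $\Gamma$ is a prime
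divisor, then $\langle\alpha^{n-1}\rangle\cdot\Gamma$ is the restricted volume.
This is the upper limit of $(n-1)!/k^{n-1}$ times the rank of the restriction
map $H^0(k\alpha)\to H^0(\Gamma,k\alpha)$.
\item For such $\alpha$, let $kP_k$ be the moving part of $|k\alpha|$ on a model
which resolves its base ideal. As $k$ becomes large and divisible,
$P_k^n\to\vol(\alpha)$ and
$P_k^{n-1}\cdot\gamma\to\langle\alpha^{n-1}\rangle\cdot\gamma$ for all $\gamma$.
\end{enumerate}
For an effective real divisor $D$ on a model of $M$, with $L-D$ big, we set
\begin{gather*}
\rho(D)=\frac{\vol(L-D)}V,\qquad
w(D;\gamma)=\frac nV\,\bigl\langle(L-D)^{n-1}\bigr\rangle\cdot\gamma,\\
\ent(D)=\sum_{\Gamma\subset\supp D}A(\Gamma)\,w(D;\Gamma).
\end{gather*}
By (V2) and continuity, $w(D;\Gamma)\geq0$ for all prime divisors $\Gamma$, and
\begin{equation}\label{outside}
w(D;\Gamma)\leq w(0;\Gamma)\quad\text{if}\quad\Gamma\not\subset\supp D.
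\end{equation}
Note that $w(0;\Gamma)=0$ if $\Gamma$ is exceptional over $M$. Finally we define
a decreasing function on $(0,1]$ by $e(\rho)=(1-\rho)\rho^{-1/(2n)}$.

\subsection{An integral formula}

For one valuation the next result is essentially the formula of~\cite{DL}, and
the bound $J\leq n\|\mu\|$ is a form of a familiar inequality between Aubin's
functionals. We give a proof in the generality that we need.

\begin{prop}\label{integral}
For any divisorial measure $\mu$ there is a path $D_\lambda$, $0\leq\lambda<T$,
of effective divisors on a model of $M$, with $L-D_\lambda$ big, such that each
component of $D_\lambda$ is the divisor of an atom of $\mu$, and
\begin{gather}
\sum_i\mu_iA(v_i)=\int_0^T\ent(D_\lambda)\,d\lambda,\label{entropy}\\
\nabla_\gamma\|\mu\|=\int_0^T\bigl(w(D_\lambda;\gamma)
-w(0;\gamma)\rho(D_\lambda)\bigr)\,d\lambda\label{gradient}
\end{gather}
for all classes $\gamma$ on $M$. Moreover
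$J:=\int_0^T(1-\rho(D_\lambda))\,d\lambda$ satisfies
\begin{equation}\label{Jbounds}
J\leq n\|\mu\|,\qquad\int_0^Te(\rho(D_\lambda))\,d\lambda\leq3nJ.
\end{equation}
\end{prop}
\begin{proof}
Let $c$ realize the maximum defining $\|\mu\|$. Adding a constant, we can assume
$\min_ic_i=0$. Let $c_*$ be the constant attached to the trivial valuation if
this is an atom, and $c_*=\infty$ if not. On a model containing the divisors of
all the other atoms, let $D_\lambda$ be the divisor whose coefficient along
$\Gamma$ is the largest of the numbers $(\lambda-c_i)_+/a_i$ with
$v_i=a_i\ord_\Gamma$. For $\lambda\leq c_*$, the sections of weight
$\geq k\lambda$ are those of $k(L-D_\lambda)$. Hence
\begin{equation*}
S_L(c)=\lambda_0+\frac1{L^n}\int_{\lambda_0}^{c_*}\vol(L-D_\lambda)\,d\lambda
\quad\text{for any }\lambda_0\leq\min_ic_i.
\end{equation*}
Let $T$ be the supremum of the $\lambda\leq c_*$ for which $L-D_\lambda$ is big.
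Since $D_0=0$ and $D_\lambda$ is convex in $\lambda$, the class $L-D_\lambda$
lies on the boundary of the big cone for at most one $\lambda$. By (V1) we may
therefore differentiate under the integral sign.

For $v_i=a_i\ord_\Gamma$ we find that $\mu_i=\partial S_L/\partial c_i$ is the
integral of $w(D_\lambda;\Gamma)/a_i$ over those $\lambda<T$ for which the
coefficient of $\Gamma$ is $(\lambda-c_i)/a_i>0$. Multiplying by $a_iA(\Gamma)$
and summing gives~\eqref{entropy}. The function
$t\mapsto\|\mu\|_{L+t\gamma}-S_{L+t\gamma}(c)$ has a minimum at $t=0$, so
$\nabla_\gamma\|\mu\|=\nabla_\gamma S_L(c)$, and this is~\eqref{gradient}.

Now put $u=\rho(D_\lambda)^{1/n}$. By (V1), $y=1-u$ is a convex nondecreasing
function of $\lambda$ which vanishes at $0$. Let $\phi$ be a function on $[0,1)$
with integral zero, which is $\geq0$ up to some $y_1>0$ and $\leq0$ thereafter.
We claim that $\int_0^T\phi(y)\,d\lambda\geq0$. This is clear if $y\leq y_1$
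throughout. Otherwise let $a>0$ be a slope of $y$ at the point where $y=y_1$.
Then $\phi(y)(a-y')\geq0$, and so
$a\int_0^T\phi(y)\,d\lambda\geq\int_0^{y(T)}\phi\geq0$.

The claim applies to $\phi=n^2(u^{n-1}-u^n)-(1-u^n)$. By homogeneity,
\eqref{gradient} and (V1), we have
$\|\mu\|=\nabla_L\|\mu\|\geq n\int_0^T(u^{n-1}-u^n)\,d\lambda$, and the first
bound in~\eqref{Jbounds} follows. The claim also applies to
$\phi=\frac83y-y(1-y)^{-1/2}$. This gives the second bound, because
$y\leq1-u^n\leq ny$.
\end{proof}

\section{Surfaces destabilized by a nodal curve}\label{unstable}

\subsection{The extremal polynomial of a nodal curve}

Let $(X,L_X)$ be a polarized surface and let $E=E_1+\dots+E_m$ be a simple
normal crossing curve on it. We write $V_X=L_X^2$, and we let
$\hat S=-2K_X\cdot L_X/V_X$ be the mean scalar curvature. We also put
\begin{equation*}
p(z)=(L_X-zE)\cdot E,\qquad\chi=-(K_X+E)\cdot E.
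\end{equation*}
Thus $\chi$ is the sum of the Euler characteristics of the $E_j$, minus twice
the number of nodes.

\begin{defn}
The \emph{extremal polynomial} of $E$ in $(X,L_X)$ is the solution $F_E$ of
\begin{equation}\label{ODE}
F_E''(z)=\chi-\hat S\,p(z),\qquad F_E(0)=0,\qquad F_E'(0)=p(0).
\end{equation}
\end{defn}

If $E$ is smooth and connected with normal bundle $\nu$, then~\eqref{ODE} is the
initial value problem of~\cite[\S2.4]{ACGT} for the ruled surface
$P(\cO\oplus\nu)\to E$, in a different normalization and with the scalar
curvature prescribed to be $\hat S$. The following is the counterpart of the
calculation in~\cite[\S4.4]{ACGT}. It is a case of the slope formula
of~\cite{RT}.

\begin{prop}\label{slope}
Suppose that $c\in\Q_{>0}$ and that $L_X-cE$ is ample. Then the deformation to
the normal cone of $E$ with parameter $c$ is a normal ample test configuration.
Its central fibre is reduced with $m+1$ components, and $\DF=2F_E(c)/V_X$.
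\end{prop}
\begin{proof}
The total space is the blow-up of $X\times\C$ along $E\times\{0\}$, which has
only ordinary double points. The central fibre consists of $X$ and a ruled
surface over each $E_j$. Put $L_z=L_X-zE$. The polarization is ample on each
component, because $L_z$ is ample for $0\leq z\leq c$.

Up to a shift, the weight of a section $\sigma$ of $kL_X$ is the largest integer
$j\leq ck$ such that $\sigma$ vanishes on $jE$. Kodaira vanishing, Riemann--Roch
and the trapezium rule give
\begin{equation*}
W_k=\sum_{j=1}^{ck}h^0(kL_X-jE)=\frac{k^3}2\int_0^cL_z^2\,dz
-\frac{k^2}2\int_0^c(K_X+E)\cdot L_z\,dz+O(k).
\end{equation*}
Hence, by~\eqref{DF}, $\frac12V_X\DF$ is the integral over $[0,c]$ of
$(K_X+E)\cdot L_z+\frac12\hat SL_z^2$. This integrand has the value $p(0)$ at
$z=0$ and has derivative $\chi-\hat Sp(z)$, so it equals $F_E'(z)$.
\end{proof}

\subsection{The construction}\label{construction}

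From now on we fix $n\geq2$, a smooth projective surface $X_0$, and a very ample
divisor $H$ on $X_0$. We put
\begin{equation*}
\eps=\frac1{20n},\qquad s=2-\eps.
\end{equation*}
Choose $m$ general curves in $|H|$ and a general curve in $|2mH|$. Let $X_1$ be
the blow-up of $X_0$ at the points where the last curve meets the other $m$.
Denote the strict transforms of these curves by $E_1,\dots,E_m$ and $G$, and let
$E=\sum_jE_j$. Then $G\sim E+mH$, and $G$ is disjoint from $E$, so $|G|$ has no
base points. Also $G$ has degree one on each exceptional curve. Therefore any
positive multiple of $G$, added to an ample class from $X_0$, is ample on $X_1$.
We have $K_{X_1}=-G+2mH+K_{X_0}$.

Let $X_2$ be the double cover of $X_1$ branched along a general member of
$|4G+2H|$. This member is smooth, avoids the nodes of $E$, and meets each $E_j$
transversally in a nonempty set. Hence the preimages of the $E_j$, for which we
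keep the same names, are smooth and connected, and they have normal crossings.
The class $K_{X_2}=G+2mH+K_{X_0}+H$ is ample for large $m$.

Let $X$ be $X_1$ or $X_2$, and let $q=H^2$, computed on $X$. In both cases
$H-E_j$ is linearly equivalent to an effective divisor, and
\begin{gather*}
E_i\cdot E_j=q\quad(i\neq j),\qquad E_j^2=-q(2m-1),\qquad H\cdot E_j=q,\\
G\cdot E_j=0,\qquad G\cdot H=2qm,\qquad G^2=2qm^2,\qquad E^2=-qm^2.
\end{gather*}
Moreover $K_X=\pm G+2mH+\Theta$, where $\Theta$ comes from $X_0$ and is
independent of $m$. We polarize $X$ by
\begin{equation}\label{LX}
L_X=K_X+sE=gG+\eps mH+\Theta,\qquad g=s\pm1\in\{1-\eps,\,3-\eps\}.
\end{equation}
Define $\ell$ and $\eta$ by $L_X\cdot E_j=q\ell$ and $\eta=sL_X\cdot E/V_X$.
Note that $\ell=\eps m+\Theta\cdot H/q$ does not depend on $j$, and that
$\hat S=-2(1-\eta)$.

\begin{lemma}\label{numerics}
For large $m$, the class $L_X-zE$ is ample for $0\leq z\leq\frac12$, the surface
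$X$ has no nonzero holomorphic vector fields, and
\begin{equation}\label{bounds}
\tfrac12\eps m\leq\ell\leq2\eps m,\qquad L_X\cdot H\leq6qm,\qquad
0<\eta\leq2\eps.
\end{equation}
\end{lemma}
\begin{proof}
For large $m$ the class $\eps mH+\Theta$ is ample on $X_0$. Hence
$L_X-zE=(g-z)G+(\eps+z)mH+\Theta$ is ample, and $V_X\geq g^2G^2$. The
bounds~\eqref{bounds} follow from $\ell=\eps m+O(1)$, from
$L_X\cdot H=q(2gm+\ell)$, and from $\eta\leq\ell/(g^2m)$.

The surface $X_2$ is of general type, so it has no vector fields. A vector field
on $X_1$ is tangent to the negative curves $E_j$, so it vanishes at the nodes of
$E$. Each $E_j$ contains at least three nodes, so the field vanishes along $E$.
It thus descends to a section of $TX_0\otimes\cO(-mH)$, which is zero for large
$m$.
\end{proof}

We assume henceforth that $m$ is as in this lemma.

\begin{prop}\label{negative}
We have $F_E(\frac12)<0$.
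\end{prop}
\begin{proof}
Here $p(z)=qm\ell+qm^2z$. Since $K_X+E=L_X-(1-\eps)E$, we also have
$\chi=-qm\ell-(1-\eps)qm^2$. Integrating~\eqref{ODE} and using $-\hat S\leq2$,
we get
\begin{equation*}
F_E(\tfrac12)\leq\tfrac58qm\ell-\tfrac18(1-\eps)qm^2+\tfrac1{24}qm^2
\leq qm^2\bigl(\tfrac{11}8\eps-\tfrac1{12}\bigr).
\end{equation*}
This is negative because $\eps\leq\frac1{40}$.
\end{proof}

\section{Stability with respect to few valuations}\label{stable}

Let $N$ be the integer part of $m/(480n)=\eps m/24$. By~\eqref{bounds},
$\ell\geq12N$. For $I\subset\{1,\dots,m\}$ we write $E_I=\sum_{i\in I}E_i$.

\subsection{A counting inequality}\label{counting}

Requiring the sections of $L_X$ to vanish along $E_I$ raises their degree on
$E_I$, because the $E_i$ are very negative. This is the source of the
instability. But it also lowers their degree on each of the remaining
components. The next lemma says that the second effect wins when $I$ is small.

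\begin{lemma}\label{count}
Suppose $\#I\leq2N$. Let $Z$ be an effective $\Q$-divisor on $X$ with $L_X-Z$
nef, and let $x$ be the sum of the coefficients in $Z$ of the $E_i$ with
$i\in I$. Then
\begin{equation*}
sq(m-\#I)\min(\ell,x)+(s-1)\,Z\cdot E_I\geq0.
\end{equation*}
\end{lemma}
\begin{proof}
Since $Z$ is effective and $E_i^2>-2qm$, we have $Z\cdot E_I\geq-2qmx$. If
$x\leq\ell$, the left hand side is therefore at least
\begin{equation*}
qx\bigl(s(m-2N)-2(s-1)m\bigr)=qx(\eps m-2sN)\geq0.
\end{equation*}
Now suppose $x>\ell$. The classes $L_X-Z$ and $H$ are nef, while $H-E_i$ and $Z$
are effective. Hence
\begin{equation*}
-Z\cdot E_i\leq(L_X-Z)\cdot E_i\leq(L_X-Z)\cdot H\leq L_X\cdot H\leq6qm.
\end{equation*}
As $s(m-2N)\geq m$ and $s-1<1$, the left hand side is at least
$qm(\ell-12N)\geq0$.
\end{proof}

\subsection{Products with small curves}\label{products}

Let $Y=C_1\times\dots\times C_r$ be a product of $r=n-2$ curves of genus two,
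and let $M=X\times Y$. For a rational number $\kappa>0$, to be chosen large, we
put
\begin{equation*}
f_a=K_{C_a}/\kappa,\qquad L=L_X+f_1+\dots+f_r.
\end{equation*}
We write $E_j$ also for $E_j\times Y$. Then, by~\eqref{LX},
\begin{equation}\label{KM}
K_M=L-sE+(\kappa-1)(f_1+\dots+f_r).
\end{equation}
In the notation of \S\ref{volumes}, we have $w(0;f_a)=1$, and
$w(0;\gamma)=2L_X\cdot\gamma/V_X$ for classes $\gamma$ on $X$.

The last term in~\eqref{KM} penalizes linear systems which vary in the
directions of $Y$. The following lemma makes this quantitative. It is trivial
when $n=2$, and we prove it in Appendix~\ref{app}.

\begin{lemma}\label{product}
Let $P$ be a nef and big $\Q$-divisor on a model of $M$, such that $L-P$ is
$\Q$-linearly equivalent to an effective divisor. Put
\begin{equation*}
\rho=P^n/V,\qquad w(\gamma)=nP^{n-1}\cdot\gamma/V,\qquad
\tau=\textstyle\sum_a\bigl(w(f_a)-\rho\bigr),
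\end{equation*}
and let $P_X$ be the pushforward to $X$ of the restriction of $P$ to a general
fibre over $Y$. Then $\tau\geq0$. Moreover, for any class $\gamma$ on $X$ and
any $\theta>0$, there is a constant $C$, independent of $P$ and $\kappa$, such
that
\begin{equation*}
\bigl|w(\gamma)-2P_X\cdot\gamma/V_X\bigr|\leq C\tau+\theta\,e(\rho).
\end{equation*}
\end{lemma}

For $D$ as in \S\ref{volumes} we now define
\begin{equation*}
\tau(D)=\textstyle\sum_a\bigl(w(D;f_a)-\rho(D)\bigr),\qquad
R(D)=s\bigl(w(0;E)-w(D;E)\bigr)+\ent(D).
\end{equation*}
By (V3), continuity and Lemma~\ref{product}, $\tau(D)\geq0$. We
substitute~\eqref{KM} into~\eqref{beta} and apply Proposition~\ref{integral}.
Since $\nabla_L\|\mu\|=\|\mu\|$ and $s\,w(0;E)=2\eta$, the result is
\begin{equation}\label{master}
\beta(\mu)=\|\mu\|-2\eta J
+\int_0^T\bigl(R(D_\lambda)+(\kappa-1)\tau(D_\lambda)\bigr)\,d\lambda.
\end{equation}

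\begin{prop}\label{pointwise}
For any $\theta>0$ there is a constant $C$, independent of $\kappa$, with the
following property. Let $D$ be an effective divisor on a model of $M$, with
$L-D$ big, whose components have at most $N$ distinct images in $M$. Then
\begin{equation*}
R(D)\geq-C\tau(D)-\theta\,e(\rho(D)).
\end{equation*}
If $n=2$, then $R(D)\geq0$.
\end{prop}
\begin{proof}
Both sides are continuous in the coefficients of $D$ as long as its support is
fixed, so we can assume that $D$ is rational. Let $I$ be the set of $i$ such
that $E_i$ contains the image of some component of $D$. No three of the $E_i$
meet, so $\#I\leq2N$.

We first bound $\ent(D)$. The pair $(M,E_I)$ is log canonical, so
$A(\Gamma)\geq\ord_\Gamma(E_I)$ for all $\Gamma$. Applying~\eqref{outside} to
the components of the total transform of $E_I$ which are not in $\supp D$, we
obtain
\begin{equation}\label{entbound}
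\ent(D)\geq\sum_{\Gamma\subset\supp D}\ord_\Gamma(E_I)\,w(D;\Gamma)
\geq w(D;E_I)-w(0;E_I).
\end{equation}

Next we treat the components $E_j$ with $j\notin I$. Regard $H^0(k(L-D))$ as a
subspace of $H^0(M,kL)$, and let $kx_{i,k}$ be the least order of vanishing
along $E_i$ of its nonzero elements. As $k$ becomes large and divisible,
$x_{i,k}$ decreases to a limit $x_i$. Put $x=\sum_{i\in I}x_i$. No component of
the total transform of $E_j$ lies in $\supp D$. So, by~\eqref{outside}, only the
strict transform contributes to $w(D;E_j)$, and we can compute this contribution
by (V2). The restrictions to $E_j\times Y$ of our sections are sections of
$k(L-\sum_{i\in I}x_{i,k}E_i)$. The class $L-\sum_{i\in I}x_iE_i$ has degree
$q(\ell-x)$ on the curve $E_j$, so its volume on $E_j\times Y$ is
$(\ell-x)_+/\ell$ times that of $L$. Since $w(0;E_j)=2q\ell/V_X$, it follows
that
\begin{equation}\label{loss}
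w(0;E_j)-w(D;E_j)\geq2q\min(\ell,x)/V_X\qquad(j\notin I).
\end{equation}
Combining~\eqref{entbound} and~\eqref{loss}, we have
\begin{equation}\label{Rbound}
R(D)\geq\frac{2sq}{V_X}(m-\#I)\min(\ell,x)+(s-1)\bigl(w(0;E_I)-w(D;E_I)\bigr).
\end{equation}

Finally we estimate the last term. Let $P_k$ be as in (V3), for $\alpha=L-D$.
Then $L-P_k$ is represented by an effective divisor, namely $D$ plus $1/k$ times
the fixed part of $|k(L-D)|$. Restrict this divisor to a general fibre over $Y$
and push it forward to $X$. We obtain an effective $\Q$-divisor $Z_k$ on $X$,
whose coefficient along $E_i$ is $x_{i,k}$, and such that $L_X-Z_k=(P_k)_X$.
This last class is nef, being the pushforward of a nef class on a surface. We
apply Lemma~\ref{product} to $P_k$, with $\gamma=E_I$. There are finitely many
sets $I$, so one constant $C$ serves for all of them. Letting $k\to\infty$, we
find that
\begin{equation*}
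w(0;E_I)-w(D;E_I)\geq\frac2{V_X}\limsup_kZ_k\cdot E_I
-C\tau(D)-\theta\,e(\rho(D)),
\end{equation*}
where the last two terms can be omitted if $n=2$. We insert this
in~\eqref{Rbound} and apply Lemma~\ref{count} to $Z_k$. Since
$\sum_{i\in I}x_{i,k}\to x$ and $0<s-1<1$, the proposition follows.
\end{proof}

\subsection{Proofs of the main theorems}

Take $\theta=1/(10n^2)$ in Proposition~\ref{pointwise}, and then fix
$\kappa\geq C+1$. Let $\mu$ be a divisorial measure whose atoms have at most $N$
distinct centres. Proposition~\ref{pointwise} applies to every $D_\lambda$.
Hence \eqref{master}, \eqref{Jbounds} and~\eqref{bounds} give
\begin{equation*}
\beta(\mu)\geq\|\mu\|-(2\eta+3n\theta)J
\geq(1-4n\eps-3n^2\theta)\|\mu\|=\tfrac12\|\mu\|.
\end{equation*}

By Propositions~\ref{slope} and~\ref{negative}, $(X,L_X)$ is destabilized by a
normal test configuration whose central fibre is reduced and has $m+1$
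components. Taking the product with $Y$ does not change the left hand side
of~\eqref{DF}, so $(M,L)$ has the same property. By Lemma~\ref{numerics}, $M$
has no nonzero holomorphic vector fields. This proves Theorem~\ref{precise}.

There is then no CSC metric in $c_1(L)$, by~\cite{Do2}, and in the absence of
vector fields any extremal metric is CSC. Theorem~\ref{main} follows on taking
$m$ large. \qed

\section{An example and some questions}\label{examples}

The simplest instance of the construction is a rational surface.

\begin{ex}
Take $n=2$, let $X_0=\C P^2$, and let $H$ be a line. Given $N\geq1$, put
$m=960N$. Then $X_1$ is the blow-up of the plane in $2m$ points on each of $m$
general lines, and
\begin{equation*}
L_X=\tfrac{39}{40}\,G+(24N-3)H.
\end{equation*}
The conclusions of Lemma~\ref{numerics} hold for this value of $m$. Therefore
the least number of components in the central fibre of a destabilizing normal
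test configuration lies between $N+1$ and $960N+1$.

In this example all the curves $E_j$ are rational, and $\chi=2m-m(m-1)$. Thus
the negative term in~\eqref{ODE} comes entirely from the nodes. For a subcurve
$E_I$ with $k$ components, $\chi$ is replaced by $2k-k(k-1)$, whereas
$p(0)=k\ell$. So $F_{E_I}$ is convex and increasing on $[0,\infty)$ until $k$ is
comparable to $m$.
\end{ex}

\begin{rem}
The manifolds $X_2\times Y$ have ample canonical bundle, so they carry
K\"ahler--Einstein metrics. Hence the valuative criterion can fail on a manifold
for which another polarization is uniformly K-stable.
\end{rem}

Two questions are left open by our method. First, the manifolds of
Theorem~\ref{main} vary with $N$, and their Picard numbers tend to infinity. We
do not know whether, on a fixed manifold, a bounded number of valuations detects
the instability of every unstable polarization. Second, all our examples have
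negative mean scalar curvature. We do not know whether single valuations suffice
when the mean scalar curvature is positive.

\appendix

\section{Proof of Lemma \ref{product}}\label{app}

We remove the curves $C_a$ one at a time. The tools are Fujita approximation,
the Hodge index theorem, and Siu's inequality, which states that
$\vol(\alpha-\alpha')\geq\alpha^d-d\,\alpha^{d-1}\cdot\alpha'$ for nef classes
on a $d$-fold (see~\cite{laz} for all three). Our use of the Cauchy--Schwarz
inequality follows the pattern of the energy estimates in~\cite{BJ2}. We write
$\alpha\leq\alpha'$ if $\alpha'-\alpha$ is numerically equivalent to an
effective $\Q$-divisor.

\subsection{Removing one curve}

Let $h$ be an ample class on a smooth projective variety $M'$ of dimension $d$,
where $2\leq d<n$. Let $f$ be an ample class on a curve $C'$, and let
$P\leq h+f$ be nef and big on a model of $M'\times C'$. We divide all
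intersection numbers by $h^df$, and for classes $\gamma$ on $M'$ we put
\begin{equation*}
\rho=\frac{P^{d+1}}{d+1},\qquad\rho'=P^df,\qquad
w(\gamma)=P^d\gamma,\qquad w'(\gamma)=d\,P^{d-1}f\gamma.
\end{equation*}

\begin{lemma}\label{onecurve}
We have $\rho\leq\rho'\leq1$, and $w(\gamma)\leq w'(\gamma)$ for nef $\gamma$.
For any $\theta>0$ there is a constant $C$, depending only on $\theta$ and $n$,
such that
\begin{equation*}
w'(h)-w(h)\leq C(\rho'-\rho)+\theta\,e(\rho).
\end{equation*}
\end{lemma}
\begin{proof}
Since $P-f\leq h$, the class $P-f$ is not big. The same holds for its
restriction to the strict transform of $\Gamma\times C'$, where $\Gamma$ is a
general very ample divisor on $M'$. Siu's inequality therefore gives
$\rho\leq\rho'$ and $w(\gamma)\leq w'(\gamma)$. Also $\rho'\leq(h+f)^df=1$.

Fix a large integer $k$. We define nef classes $P_0=P,P_1,\dots,P_k$ on
successive models as follows. If $P_j-f/k$ is big, then by Siu's inequality and
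Fujita approximation there is a nef class $P_{j+1}\leq P_j-f/k$ with
\begin{equation*}
P_{j+1}^{d+1}\geq P_j^{d+1}-\tfrac{d+1}k\,P_j^df-k^{-2}.
\end{equation*}
If $P_j-f/k$ is not big we take $P_{j+1}=0$, and this inequality remains true.
In either case
\begin{equation*}
P_j^dh\geq P_{j+1}^dh+\tfrac dk\,P_{j+1}^{d-1}fh.
\end{equation*}
As long as $P_j\neq0$ we have $P_j\leq h+(1-j/k)f$, and so $P_k=0$. Summing the
two inequalities over $j$, we obtain
\begin{gather*}
\frac1k\sum_{j=1}^k(P^d-P_j^d)f\leq\rho'-\rho+\frac2k,\\
w'(h)-w(h)\leq\frac dk\sum_{j=1}^k(P^{d-1}-P_j^{d-1})fh.
\end{gather*}
Let $Q$ be one of the $P_j$, and put $\Delta=(P^d-Q^d)f$. As $k$ and $\theta$
are arbitrary, it suffices to prove that
\begin{equation}\label{claim}
(P^{d-1}-Q^{d-1})fh\leq C\Delta+\theta\,e(\rho').
\end{equation}

The left hand side is at most $1$. Choose $\rho_0>0$ with
$\theta\,e(\rho_0)\geq1$. If $\rho'\leq\rho_0$ or $\Delta\geq\rho_0/2$,
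then~\eqref{claim} holds for any $C\geq2/\rho_0$. We may thus assume that
$Q^df=\rho'-\Delta\geq\rho_0/2$. Put $B=P-Q$. The left hand side
of~\eqref{claim} is the sum, over $0\leq i\leq d-2$, of the numbers $(B,h)$,
where
\begin{equation*}
(\alpha,\alpha')=\alpha\,\alpha'P^iQ^{d-2-i}f.
\end{equation*}
Fix $i$ and let $a=(P,P)$. Then $\rho'-\Delta\leq a\leq1$. Both $(B,P)$ and
$(B,Q)$ lie in $[0,\Delta]$, so $-(B,B)\leq\Delta$. Also $(B,P)\leq a$,
$(h,P)\leq1$ and $(h,h)\geq a$. Hence the components of $B$ and $h$ orthogonal
to $P$ satisfy
\begin{equation*}
-(B^\perp,B^\perp)\leq2\Delta,\qquad
-(h^\perp,h^\perp)\leq\frac1a-a\leq\frac{2(1-a)}a.
\end{equation*}
By the Hodge index theorem the form is negative semidefinite on the orthogonal
complement of $P$. So, for any $\theta'>0$,
\begin{equation*}
(B,h)\leq\frac\Delta a+2\sqrt{\frac{\Delta(1-a)}a}
\leq\Bigl(1+\frac1{\theta'}\Bigr)\frac{2\Delta}{\rho_0}
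+\theta'(1-\rho'+\Delta).
\end{equation*}
Since $1-\rho'\leq e(\rho')$, taking $\theta'=\theta/n$ proves~\eqref{claim}.
\end{proof}

If $\Lambda h+\gamma$ and $\Lambda h-\gamma$ are both nef, then the first part
of the lemma gives
\begin{equation}\label{anyclass}
|w'(\gamma)-w(\gamma)|\leq\Lambda\bigl(w'(h)-w(h)\bigr).
\end{equation}

\subsection{The induction}

Let $P$ be as in Lemma~\ref{product}. For $0\leq b\leq r$, identify
$M_b=X\times C_1\times\dots\times C_b$ with a general fibre of
$M\to C_{b+1}\times\dots\times C_r$. Computing intersection numbers over this
fibre, put
\begin{equation*}
\rho_b=\frac{P^{b+2}}{L^{b+2}},\qquad
w_b(\gamma)=\frac{(b+2)P^{b+1}\gamma}{L^{b+2}}.
\end{equation*}
Then $\rho_r=\rho$ and $w_r=w$, while $w_0(\gamma)=2P_X\cdot\gamma/V_X$. When
Lemma~\ref{onecurve} is applied to $M_b=M_{b-1}\times C_b$, the quantities
$\rho,\rho',w,w'$ which appear there are $\rho_b,\rho_{b-1},w_b,w_{b-1}$.
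Moreover $w_b(f_b)=\rho_{b-1}$. In particular $w_r(f_r)\geq\rho_r$. The order of
the curves is arbitrary, so every summand of $\tau$ is nonnegative. We also see
that $\rho_b\geq\rho$, and hence $e(\rho_b)\leq e(\rho)$, for all $b$.

Let us call a quantity \emph{controlled} if, for every $\theta>0$, its absolute
value is at most $C\tau+\theta\,e(\rho)$, for some $C$ independent of $P$ and
$\kappa$. We show by descending induction on $b$ that $w_b(f_a)-\rho_b$ is
controlled for all $a\leq b$. For $b=r$ these are the summands of $\tau$.

Suppose the statement holds for some $b\geq1$. Taking $a=b$, we see that
$\rho_{b-1}-\rho_b$ is controlled. By Lemma~\ref{onecurve}
and~\eqref{anyclass}, so is $w_{b-1}(\gamma)-w_b(\gamma)$ in two cases. The
first is $\gamma=f_a$ with $a<b$, where we can take $\Lambda=1$. The second is
that of a fixed class $\gamma$ on $X$, where we can take any $\Lambda$ such that
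$\Lambda L_X\pm\gamma$ are nef. The first case gives the statement for $b-1$.
Summing the second over $b$ shows that $w_0(\gamma)-w_r(\gamma)$ is controlled,
which is the assertion of Lemma~\ref{product}. \qed

\end{document}
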